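# Edgeworth Expansions and Optimal Bootstrap Approximations for Grenander-type Estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Grenander estimator and the isotonic least squares estimator have Chernoff-type limit laws. We derive Edgeworth expansions for both, at a point where the function of interest has any finite degree of flatness $q$. In smooth models the remainder is $o(n^{-1/2})$, and the error distribution enters only through three moments. In the cube root case the correction has a closed form, and the remainder is of order $n^{-2/3}$ up to logarithms. We use the expansions to construct a bootstrap that does not need to know $q$ and that estimates the sampling distribution at rate $n^{-(\mathfrak s-q)/(2\mathfrak s+1)}$ under smoothness $\mathfrak s$. In regression this rate is minimax optimal. With enough smoothness, the bootstrap is more accurate than the limit law with all nuisance parameters known. We also show that the reshaped bootstrap of Cattaneo, Jansson and Nagasawa (2024) gives no such refinement, even when its drift is known, which addresses a question they raise.

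## 1. Introduction

Estimators of monotone functions need no smoothing parameter, but their large sample behavior is nonstandard. At a point with nonzero derivative they converge at the cube root rate to the law of Chernoff (1964). At flatter points, both the rate and the law change (Wright, 1981). Groeneboom and Jongbloed (2014) survey this theory, and Westling and Carone (2020) extend it to a broad class of generalized Grenander-type estimators.

The nonparametric bootstrap is inconsistent in these problems (Kosorok, 2008; Sen, Banerjee and Woodroofe, 2010). Consistency can be restored by smoothing (see also Groeneboom and Jongbloed, 2023; Tran et al., 2026). It can also be restored by reshaping the drift of the bootstrap process, as in Cattaneo, Jansson and Nagasawa (2024), henceforth CJN, whose method adapts to the degree of flatness. Other intervals avoid estimating the sampling distribution altogether (Banerjee and Wellner, 2001; Deng, Han and Zhang, 2021; Mallick, Sarkar and Kuchibhotla, 2023).

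In regular problems, the main argument for the bootstrap is that it can be more accurate than the limit law. That argument rests on Edgeworth expansions (Hall, 1992), and we know of no such expansion around a Chernoff-type law. The closest result is the Berry–Esseen bound of Han and Kato (2022) for isotonic regression, which is of order $n^{-1/3}$ up to logarithms in the cube root case. CJN leave open whether their bootstrap is provably more accurate than simulating the limit law.

This paper supplies the higher-order theory for the two canonical Grenander-type estimators. Theorem 1 gives the expansion for every degree of flatness, uniformly over a class of models, and Theorem 2 computes its first term. Theorem 3 gives a flatness robust bootstrap with asymptotic refinements, together with a matching lower bound. Theorem 4 shows that the reshaped bootstrap is not second-order accurate. At a point of flatness three, for example, the limit law is generally off by order $n^{-1/7}$, while the attainable rate approaches $n^{-1/2}$ as smoothness increases.

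The main obstacle is that the minimum of a jump process differs from its Brownian counterpart by an overshoot. In the cube root case this effect is as large as the correction we seek, and strong approximations do not resolve it. We handle it with a boundary-layer martingale, building on corrected diffusion approximations (Chernoff, 1965; Siegmund, 1979; Gobet and Menozzi, 2010). The closed form starts from the heat equation description of Chernoff's law (Chernoff, 1964; Groeneboom, 1989).

We do not treat estimators whose primitive involves estimated nuisance functions. For lattice responses, such as current status data, our expansion stops one term earlier and gives no correction when $q=1$.

Section 2 gives the setup, Section 3 the expansions, Section 4 the bootstrap results, and Section 5 explicit formulas. Appendix A contains three technical lemmas and Appendix B the proofs.

### 1.1 Notation and Definitions

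The constants $c,C>0$ may change from line to line. They depend only on the quantities $q,\mathfrak s,M$ of Assumption A. We write $a\lesssim b$ if $|a|\le Cb(\log n)^C$, and $a=\tilde O(b)$ with the same meaning. A quantity is *negligible* if it is $O(n^{-k})$ for every $k$.

A function of $z\in\mathbb R$ is *universal* if it is smooth, depends only on $q$ and on which of the two examples is considered, and decays exponentially together with all its derivatives. We write $B$ for two-sided Brownian motion and $\mathbb P^*$ for bootstrap probability given the data.

## 2. Setup

We estimate a non-decreasing function $\theta_0$ at a point $x$ from an i.i.d. sample of size $n$. Each example comes with a weight $\varphi$, a local variance $\omega$, a skewness constant $\kappa$, and a process $\Upsilon(u)$ indexed by a level $a$.

**Example 1 (Monotone Density Estimation).** The variable $X$ has non-decreasing density $\theta_0$ on $[0,u_0]$, and $\hat\theta_n$ is the Grenander estimator. Set
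$$\varphi=1,\qquad \omega=\theta_0,\qquad \kappa=1,\qquad \Upsilon(u)=\sum_i 1(X_i\le u)-nau .$$

**Example 2 (Monotone Regression Estimation).** We observe $Y=\theta_0(X)+e$ with $\mathbb E[e|X]=0$, and $X$ has density $\varphi$. The estimator $\hat\theta_n(x)$ is the isotonic least squares fit at the largest $X_i\le x$. With $\sigma^2(u)=\mathbb E[e^2|X=u]$, set
$$\omega=\varphi\sigma^2,\qquad \kappa=\frac{\mathbb E[e^3|X=x]}{\sigma^2(x)},\qquad \Upsilon(u)=\sum_i (Y_i-a)1(X_i\le u).$$

Fix an odd integer $q$, a smoothness index $\mathfrak s>q$, and $M\ge1$. Put
$$\varrho=\min\{\mathfrak s-q,\;q+1\},\qquad m=\lceil\varrho\rceil-1 .$$

**Assumption A.**

(A1) The support of $X$ contains $[x-1/M,x+1/M]$, and $\theta_0$ is non-decreasing with $|\theta_0|\le M$.

(A2) For $|v|\le 1/M$,
$$\theta_0(x+v)-\theta_0(x)=d\,v^qB_1(v),\qquad \varphi(x+v)=\varphi(x)B_2(v),\qquad \omega(x+v)=\omega(x)B_3(v).$$
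Here $d,\varphi(x),\omega(x)\in[1/M,M]$, and
$$\Big|B_i(v)-1-\sum_{j=1}^m b_{ij}v^j\Big|\le M|v|^\varrho,\qquad |b_{ij}|\le M .$$

(A3) In Example 2, $\mathbb E[\exp(|e|/M)|X]\le M$. If $\varrho>q$, then $e$ also has a conditional density $k(\cdot|u)$ for $u$ near $x$, and for $|\eta|,|v|\le1/M$,
$$\int e^{|y|/M}\,|k(y-\eta|x+v)-k(y|x)|\,dy\le M(|\eta|+|v|).$$

Condition (A3) allows heteroskedastic errors and error densities with jumps. Define
$$h=h_n=\Big(\frac{(q+1)^2\,\omega(x)}{n\,\varphi(x)^2d^2}\Big)^{1/(2q+1)},\qquad T_n=\frac{\hat\theta_n(x)-\theta_0(x)}{d\,h^q}.$$
The limit of $\mathbb P[T_n\le z]$ is
$$F_q(z)=\mathbb P\Big[\operatorname*{argmin}_{s\in\mathbb R}\{B(s)+s^{q+1}-(q+1)zs\}\ge0\Big].$$
In particular, $F_1$ is Chernoff's distribution function.

## 3. Higher-Order Distributional Approximation

### 3.1 Heuristics

Let $a=\theta_0(x)+dh^qz$. Let $D_+$ and $D_-$ be the depths to which $\Upsilon$ falls on the two sides of $x$:
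$$D_\pm=\sup_{v\ge0}\{\Upsilon(x)-\Upsilon(x\pm v)\}.$$
The switch relation (Groeneboom and Jongbloed, 2014) gives
$$T_n\le z\iff D_-\le D_+ . \tag{1}$$
With a Poisson sample size, the two depths are independent.

Three effects separate these depths from their Brownian limits. The drift and the variance vary over the local window, at relative order $h$. The increments are skewed, at order $h^q$. Finally, each depth is shortened by a mean overshoot, also at relative order $h^q$.

The two overshoot constants depend on the entire error distribution. However, (1) only involves their difference, which the Wiener–Hopf factorization shows to be $\kappa/3$. This is why three moments suffice.

### 3.2 Main result

**Theorem 1.** Under Assumption A,
$$\sup_{z\in\mathbb R}\Big|\mathbb P[T_n\le z]-F_q(z)-\sum_{j=1}^m h^jE_j(z)\Big|\le C\,h^{\varrho}(\log n)^C .$$
Each $E_j$ is a finite linear combination of universal functions. Its coefficients are polynomials in $d^{\pm1}$, $\varphi(x)^{\pm1}$, $\omega(x)^{\pm1}$, the $b_{il}$ with $l\le j$, and, if $j=q$, $\kappa$.

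If $\mathfrak s\ge 2q+1$, the remainder is $\tilde O(n^{-(q+1)/(2q+1)})=o(n^{-1/2})$. To describe the first term, put
$$\alpha=b_{11}+b_{21}-\Big(1+\frac q2\Big)b_{31},\qquad \beta=b_{21}-b_{31},\qquad \gamma=\frac{d\,\varphi(x)\,\kappa}{(q+1)\,\omega(x)} .$$
Let $\iota=1$ in Example 1 and $\iota=0$ in Example 2.

For $q=1$, define
$$g(r)=\frac{\partial}{\partial y}\,\mathbb P[\,y+B(s)+2rs+s^2>0\text{ for all }s\ge0\,]\Big|_{y=0+}.$$
Chernoff's density is $f(z)=g(z)g(-z)/2$. The function $g$ has the Airy representation (Groeneboom, 1989; Groeneboom, Lalley and Temme, 2015)
$$g(r)=\frac{e^{2r^3/3}}{2^{2/3}\pi}\int_{\mathbb R}\frac{e^{-irv}}{\mathrm{Ai}(i2^{-1/3}v)}\,dv .$$
Set
$$J(z)=\int_z^\infty vf(v)\,dv,\qquad K(z)=g'(z)g(-z)+g(z)g'(-z).$$

**Theorem 2.** Suppose Assumption A holds with $\mathfrak s>q+1$.

(a) If $q=1$, then
$$E_1(z)=\frac{2\alpha+4\gamma}{3}J(z)-\frac{\alpha+\gamma}{24}K(z)+\frac{\beta}{3}z^2f(z)-\frac{\iota\,\theta_0(x)}{8}f'(z).$$

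(b) If $q\ge3$, then
$$E_1(z)=(q+1)\{\alpha A_{q+1}(z)-\beta zA_1(z)\}-\frac{\iota\,\theta_0(x)}{2(q+1)^2}F_q''(z).$$
The universal functions $A_j$ are defined in (3). They satisfy $A_j(-z)=(-1)^jA_j(z)$ and $A_{q+1}(0)<0$.

In Example 2 the function $E_1$ is even. The next result therefore follows at once.

**Corollary 1.** Under the assumptions of Theorem 2,
$$\sup_z|\mathbb P[T_n\le z]-F_q(z)|=h\sup_z|E_1(z)|+o(h).$$
In Example 2,
$$\sup_{z\ge0}\big|\mathbb P[|T_n|\le z]-\{2F_q(z)-1\}\big|\lesssim h^{\min\{\varrho,2\}} .$$

## 4. Implementation

### 4.1 An Optimal Bootstrap

By Theorem 1, a bootstrap only has to reproduce finitely many local parameters. Let $\delta_n=n^{-1/(2\mathfrak s+1)}$.

**Assumption B.** There is an estimator $\hat q$ with $\mathbb P[\hat q=q]\to1$. There are estimators of $d,\varphi(x),\omega(x),\kappa$ with errors $O_{\mathbb P}(\delta_n^{\mathfrak s-q})$, and of $b_{ij}$, $j\le m$, with errors $O_{\mathbb P}(\delta_n^{\mathfrak s-q-j})$.

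Let $\mathcal P$ be the class of models that satisfy Assumption A and the following Hölder conditions on $[x-1/M,x+1/M]$. The function $\theta_0$ has Hölder norm of order $\mathfrak s$ at most $M$. In Example 2, the functions $\varphi$, $\mathbb E[Y^2|X=\cdot\,]$ and $\mathbb E[Y^3|X=\cdot\,]$ have Hölder norms of order $\mathfrak s-q$ at most $M$.

Assumption B holds uniformly on $\mathcal P$ for kernel and local polynomial estimators with bandwidth $\delta_n$. Indeed, these estimate the $j$th derivative of a function of Hölder order $r>j$ with error $O_{\mathbb P}(\delta_n^{r-j}+(n\delta_n^{2j+1})^{-1/2})$ (Stone, 1980). For $\hat q$, take the least odd $j<\mathfrak s$ for which the estimate of $\theta_0^{(j)}(x)$ exceeds $1/\log n$. As in CJN, a lower bound on the smoothness is treated as known.

Define $\tilde\theta,\tilde\varphi,\tilde\omega$ by inserting these estimates in (A2) and dropping the remainders. Use them on $|v|\le\hat\delta$. Here $\hat\delta$ is the largest of $1/2,1/4,\dots$ for which $\tilde\theta$ is non-decreasing, the fitted $B_i$ lie in $[1/2,2]$, and the fitted density of $X$ has mass less than one. Complete the model as follows.

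- In Example 1, let $\tilde\theta(x)$ be the estimate of $\omega(x)=\theta_0(x)$. Extend $\tilde\theta$ by zero to the left, and by a constant to the right until its mass is one.
- In Example 2, let $\tilde\theta(x)=0$. Extend $\tilde\theta$ and $\tilde\sigma^2=\tilde\omega/\tilde\varphi$ by constants, and extend $\tilde\varphi$ to any density. Draw errors $\tilde\sigma(X^*)(Z+V)/\sqrt2$. Here $Z$ is standard normal, and $V$ is an independent standardized two-point variable whose skewness is chosen to reproduce $\hat\kappa$.

Let $\hat\theta_n^*$ be the estimator computed from $n$ draws from this model.

**Theorem 3.** (a) Under Assumptions A and B,
$$\sup_t\Big|\mathbb P^*[\hat\theta_n^*(x)-\tilde\theta(x)\le t]-\mathbb P[\hat\theta_n(x)-\theta_0(x)\le t]\Big|=O_{\mathbb P}\big(n^{-(\mathfrak s-q)/(2\mathfrak s+1)}\big).$$
With the estimators described above, this holds uniformly on $\mathcal P$.

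(b) In Example 2 with $M$ large, for every sequence of estimators $\hat G_n$,
$$\liminf_n\,\sup_{\mathcal P}\,\mathbb P\Big[\sup_t\big|\hat G_n(t)-\mathbb P[\hat\theta_n(x)-\theta_0(x)\le t]\big|\ge c\,n^{-(\mathfrak s-q)/(2\mathfrak s+1)}\Big]\ge\frac14 .$$

The rate in (a) is $o(h)$ exactly when $\mathfrak s>q+1+2/(2q-1)$. In that case, whenever $E_1\ne0$, the feasible bootstrap is more accurate than the limit law with known nuisance parameters.

### 4.2 The Reshaped Bootstrap

In Example 2, let $\hat\Gamma_n(u)=n^{-1}\sum_iY_i1(X_i\le u)$ and $\hat\Phi_n(u)=n^{-1}\sum_i1(X_i\le u)$. Let $\hat\Gamma_n^*,\hat\Phi_n^*$ be the same sums with bootstrap weights $W_i$. The reshaped bootstrap with known drift uses
$$\tilde\Gamma_n^*(u)=\hat\Gamma_n^*(u)-\hat\Gamma_n(u)+\hat\theta_n(x)\hat\Phi_n(u)+\mathcal D\,(u-x)^{q+1},\qquad \mathcal D=\frac{d\,\varphi(x)}{q+1}.$$
Its estimator $\tilde\theta_n^*(x)$ is the left slope at $\hat\Phi_n^*(x)$ of the greatest convex minorant of the diagram $(\hat\Phi_n^*(u),\tilde\Gamma_n^*(u))$. Here $u$ runs over the left end of the support and the $X_i$ with $W_i>0$.

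**Theorem 4.** Let $X$ be uniform on $[x-\frac14,x+\frac14]$, let $e$ be standard normal and independent of $X$, and let $\theta_0(x+v)=v^q+bv^{q+1}$. Let the weights be nonnegative, exchangeable and independent of the data, with sum $n$ and bounded variance. Then, for all but at most one $b\in[-1,1]$,
$$\sup_t\Big|\mathbb P^*[\tilde\theta_n^*(x)-\hat\theta_n(x)\le t]-\mathbb P[\hat\theta_n(x)-\theta_0(x)\le t]\Big|\ne o_{\mathbb P}(h_n).$$

By Corollary 1, the limit law with known parameters has error $O(h_n)$ in these models. So the reshaped bootstrap does not improve on the order of that error, even though the models are analytic.

## 5. Examples

Let $q=1$ and $\mathfrak s\ge3$, and evaluate all functions of the model at $x$. In both examples,
$$\mathbb P[T_n\le z]=F_1(z)+hE_1(z)+\tilde O(n^{-2/3}).$$

### 5.1 Monotone Density Estimation

Here $h=(4\theta_0/(n\theta_0'^2))^{1/3}$, and
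$$E_1=\Big(\frac{\theta_0''}{\theta_0'}-\frac{\theta_0'}{\theta_0}\Big)\frac J3-\Big(\frac{\theta_0''}{\theta_0'}-\frac{2\theta_0'}{\theta_0}\Big)\frac K{48}-\frac{\theta_0'}{3\theta_0}z^2f-\frac{\theta_0}{8}f' .$$
The last term is odd. It reflects the fixed sample size, and it does not cancel in symmetric intervals.

### 5.2 Monotone Regression Estimation

If the errors are independent of $X$, then $h=(4\sigma^2/(n\varphi\theta_0'^2))^{1/3}$, and
$$E_1=\Big(\frac{\theta_0''}{\theta_0'}-\frac{\varphi'}{\varphi}\Big)\Big(\frac J3-\frac K{48}\Big)+\frac{\theta_0'\,\mathbb E[e^3]}{\sigma^4}\Big(\frac{2J}3-\frac K{48}\Big).$$
The first term is due to curvature of $\theta_0$ in the quantile scale of the design. The second is due to skewness.

## Appendix A. Technical Results

### A.1 The Killed Diffusion

Let $\mu_z(s)=(q+1)(s^q-z)$ and $\mathcal L=\partial_s+\frac12\partial_y^2+\mu_z(s)\partial_y$. Let $Y_r$, $r\ge s$, be Brownian motion with drift $\mu_z$ started from $Y_s=y$, and let $\tau$ be its hitting time of zero. Define
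$$U(z,s,y)=\mathbb P[\tau=\infty],\qquad \mathcal KQ(z,s,y)=\mathbb E\int_s^\tau Q(z,r,Y_r)\,dr .$$
Let $\mathcal S$ be the set of smooth functions on $\mathbb R\times[0,\infty)^2$ whose derivatives of every order, including order zero, each obey a bound
$$C(1+|z|+s)^C\min\{1,\exp(Cz_+^2-cy)\}.$$
Call a function *admissible* if it is obtained from $\partial_yU$ by finitely many sums, differentiations, multiplications by polynomials in $(z,s)$, and applications of $\mathcal K$. In this subsection, constants may depend on the function.

**Lemma A.1.** (a) We have $1-U\in\mathcal S$, $\mathcal LU=0$ and $U(z,s,0)=0$. For $Q\in\mathcal S$, the function $\mathcal KQ$ is the unique $V\in\mathcal S$ with $\mathcal LV=-Q$ and $V(z,s,0)=0$.

(b) If $V$ is $U$ or is admissible, then $|V(z,0,y)|\le C(1+z)^C\min\{1,e^{y-cz}\}$ for $z\ge0$.

*Proof.* (a) Since $\int_0^\infty(1-\mu_z)_+\le C(1+z_+^2)$, for $0<c\le1$ we have
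$$\mathbb E e^{-cY_r}\le \exp\{C(1+z_+^2)-cy-c(r-s)/2\}.$$
Integrating over $r$ gives the required bound on $\mathcal KQ$. The maximal inequality for the exponential martingale gives the bound on $1-U$. Both functions solve the stated Dirichlet problems, and uniqueness follows from Itô's formula and the display.

Rescale parabolically on cylinders of radius $(1+|z|+s)^{-q}$. The rescaled drift and its derivatives are then bounded. Interior and boundary Schauder estimates bound every $(s,y)$-derivative of a solution by its supremum and by derivatives of the source on a slightly larger cylinder (Ladyzhenskaya, Solonnikov and Ural'ceva, 1968, Chapter IV). Undoing the scaling costs a polynomial factor.

Taking differences in $z$ shows that $\partial_z\mathcal KQ=\mathcal K\{\partial_zQ-(q+1)\partial_y\mathcal KQ\}$, and likewise $\partial_zU=-(q+1)\mathcal K\partial_yU$. Induction completes (a).

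(b) For $s\le1$ we have $U\le\mathbb Ee^{Y_2}\le Ce^{y-z}$. Suppose $Q$ and its derivatives obey the asserted bound for $s\le s_0$. For $s\le s_0/2$, split the integral defining $\mathcal KQ$ at $s_0$. Up to a polynomial factor, the first part is at most $\sup_{r\le s_0}\mathbb Ee^{Y_r-cz}$ and the second is at most $\mathbb P[Y_{s_0}>0]$. Both are $O(e^{y-c'z})$ for some $c'>0$. The Schauder estimates transfer the bound to derivatives on a shorter time interval, and induction applies. ∎

Define
$$\langle V,V'\rangle(z)=\int_0^\infty V(-z,0,y)\,\partial_yV'(z,0,y)\,dy . \tag{2}$$
The function $U(\pm z,0,\cdot)$ is the distribution function of the limiting depth on the side $\pm$. Hence $F_q=\langle U,U\rangle$.

For large $|z|$, one factor in (2) obeys Lemma A.1(b), while the other, less its limit at $y=\infty$, is at most $C|z|^Ce^{-cy}$. Thus $F_q$ has exponential tails. Every bracket with one admissible argument, the other being admissible or $U$, is universal.

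With $V_j=\mathcal K(s^j\partial_yU)$, put
$$A_j(z)=(-1)^{j+1}\langle V_j,U\rangle(z)-\langle V_j,U\rangle(-z). \tag{3}$$
The parity of $A_j$ is immediate. Since $\partial_yU>0$ by the strong maximum principle, $A_{q+1}(0)<0$.

### A.2 The Overshoot

Suppose $\varrho>q$. In Example 1, let $\xi^\circ(t)=N(t)-t$ for a standard Poisson process $N$. In Example 2, let $\xi^\circ$ be compound Poisson with jump measure $k(y|x)\,dy/\sigma^2(x)$.

Let $\mathcal A_\pm$ be the generator of $\pm\xi^\circ$. Let $O_\pm(w)$ be the expected distance below zero when $w\pm\xi^\circ$ first enters $(-\infty,0]$. In particular, $O_\pm(w)=-w$ for $w\le0$.

**Lemma A.2.** There are constants $\rho_\pm\in[0,C]$ with $\rho_--\rho_+=\kappa/3$ such that $R_\pm=O_\pm-\rho_\pm$ satisfies
$$|R_\pm(w)|\le Ce^{-cw}\ \text{ on }\mathbb R,\qquad \mathcal A_\pm R_\pm=0\ \text{ on }(0,\infty).$$
In Example 1, also $|R_\pm'(w)|\le Ce^{-cw}$ for almost all $w>0$.

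*Proof.* The identity $\mathcal A_\pm R_\pm=0$ is the Markov property. In Example 1 it also bounds $R'_\pm$ in terms of $R_\pm$. In that example $\xi^\circ$ has no downward jumps, so $O_+=0$ on $(0,\infty)$ and $\rho_+=0$.

In the remaining cases, the descending ladder height $H$ has a density $\chi(y)\le Ce^{-cy}$. In Example 1 it is uniform on $(0,1)$. In Example 2, (A3) gives $k(y|x)\le Ce^{-|y|/M}$. The density $\chi$ is obtained by integrating the step density against the ascending ladder renewal measure (Feller, 1971, Chapter XII). That measure gives mass at most $C$ to unit intervals, because a step exceeds $c$ with probability at least $c$.

Let $\rho=\mathbb EH^2/(2\mathbb EH)$. On $(0,\infty)$ we have the renewal equation
$$R=R*\chi+r_0,\qquad r_0(w)=\mathbb E(H-w)_+-\rho\,\mathbb P[H\ge w],\qquad \int_0^\infty r_0=0.$$
We follow Stone (1965). The Laplace transform of $R-r_0$ is $\hat r_0\hat\chi/(1-\hat\chi)$. The bound on $\chi$ gives $|1-\hat\chi(p)|\ge c\min\{|p|,1\}$ on a strip $|\operatorname{Re}p|\le c$. The transform is analytic on this strip because $\hat r_0(0)=0$. It is integrable on vertical lines because $\hat r_0$ and $\hat\chi$ are square integrable there. Inversion along $\operatorname{Re}p=-c$ gives the exponential bound.

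In Example 1, $\rho_-=1/3$. In Example 2, let $H_+$ and $H_-$ be the descending and ascending ladder heights of the walk with steps $e$ given $X=x$. The Wiener–Hopf factorization reads
$$1-\mathbb E[\exp(i\lambda e)|X=x]=(1-\mathbb E\exp(i\lambda H_-))(1-\mathbb E\exp(-i\lambda H_+)).$$
The left side is $\frac12\sigma^2\lambda^2\{1+i\lambda\kappa/3+O(\lambda^2)\}$. The right side is $\lambda^2\,\mathbb EH_-\mathbb EH_+\{1+i\lambda(\rho_--\rho_+)+O(\lambda^2)\}$. Comparing them completes the proof. ∎

### A.3 Removing Poissonization

The next lemma is a Poisson–Charlier expansion, with coefficient bounds as in Shorgin (1977). Define $c_k$ by
$$(1+\zeta/n)^ne^{-\zeta}=\sum_kc_k\zeta^k .$$
Then $c_0=1$, $c_1=0$ and $c_2=-1/(2n)$. Each $c_k$ is a polynomial in $1/n$ containing only powers $n^{-j}$ with $j\ge k/2$.

**Lemma A.3.** Let $0\le\pi\le1$, $p\le1/4$ and $\Psi(\eta)=\mathbb E\,\pi(\mathrm{Poi}(np(1+\eta)))$. Then $|\Psi^{(k)}(\eta)|\le\sqrt{k!}\,\{np/(1+\eta)\}^{k/2}$. For fixed $k_0$,
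$$\mathbb E\,\pi(\mathrm{Bin}(n,p))=\sum_{k\le k_0}c_k\Psi^{(k)}(0)+O(p^{(k_0+1)/2}).$$

*Proof.* The $k$th derivative of the $\mathrm{Poi}(\lambda)$ mass function in $\lambda$, divided by the mass function, is a Charlier polynomial with second moment $k!/\lambda^k$. Cauchy–Schwarz gives the first bound.

Since $|(1+\zeta/n)^ne^{-\zeta}|\le e^{|\zeta|^2/(2n)}$, Cauchy's estimate gives $|c_k|\le(e/(nk))^{k/2}$. The $k$th term of $\sum_kc_k\Psi^{(k)}(0)$ is therefore $O(k^{1/4}p^{k/2})$. Comparing generating functions shows that the full series equals $\mathbb E\,\pi(\mathrm{Bin}(n,p))$. ∎

## Appendix B. Proofs

### B.1 Proof of Theorem 1

Let $\ell=(\log n)^2$ and $L=\ell^2$, and put
$$\varepsilon=(nh\,\omega(x))^{-1/2}=\frac{d\,\varphi(x)\,h^q}{(q+1)\,\omega(x)} .$$
Thus $\varepsilon\kappa=\gamma h^q$. It suffices to treat $|z|\le\ell$. Other values of $z$ then follow from monotonicity of distribution functions and the exponential decay of the terms of the expansion.

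In Steps 1–4 the sample size is Poisson with mean $n$, and $|z|\le2\ell$. We describe the right side of $x$. The left side is the same with $z$, $\kappa$ and $\mu_j(s)$ replaced by $-z$, $-\kappa$ and $-\mu_j(-s)$.

*Step 1: local characteristics.* Use the clock $t=n\int_x^u\omega$ and put $s=\varepsilon^2t$. Call $\{s\le L\}$ the window. The process $\xi(t)=\Upsilon(u)-\Upsilon(x)$ has independent increments. Denote its generator by $\mathcal A_t$.

In Example 1, $\xi$ has unit jumps at rate one and drift $-a/\theta_0(u)$. In Example 2, its jump measure is the law of $Y-a$ given $X=u$, divided by $\sigma^2(u)$.

Its mean rate is $(\theta_0(u)-a)\varphi(u)/\omega(u)$, which we write as $\varepsilon\mu^n(s)$. Inverting the clock and using (A2) gives, on the window,
$$\mu^n(s)=\mu_z(s)+\sum_{j=1}^mh^j\mu_j(s)+\tilde O(h^\varrho). \tag{4}$$
Each $\mu_j$ is a polynomial in $s$, $z$ and the $b_{il}$ with $l\le j$. If $\varrho>1$, then $u-x=hs\{1-b_{31}hs/2+o(h)\}$ for fixed $s$, so
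$$\mu_1(s)=(q+1)(\alpha s^{q+1}-\beta zs). \tag{5}$$

The variance rate is $1+\tilde O(\varepsilon^2)$, and the jump measure has a bounded exponential moment. If $\varrho>q$, then (A2) and (A3) also show that the third cumulant rate is $\kappa+\tilde O(h)$. Together with Lemma A.2, they give
$$|\mathcal A_tR_+(w)|=|(\mathcal A_t-\mathcal A_+)R_+(w)|\lesssim h\,e^{-cw},\qquad w>0. \tag{6}$$

*Step 2: localization.* The increments of $-\varepsilon\Upsilon$ have log-Laplace density
$$n\varphi(u)\{-\varepsilon(\theta_0(u)-a)+O(\varepsilon^2)\}.$$
For $s\ge L/2$, monotonicity gives $\theta_0(u)-a\ge ch^qL^q$, so this density is nonpositive. Thus $e^{-\varepsilon\xi}$ is a supermartingale from $s=L/2$ onward. Its mean at that time is
$$\exp\Big\{-\int_0^{L/2}\mu^n+O(L)\Big\}\le e^{-L^2/8}.$$
By the maximal inequality, outside an event of negligible probability,
$$\varepsilon\xi\ge L^2/16\quad\text{for all }s\ge L/2. \tag{7}$$
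In particular, the depth is determined within the window.

*Step 3: the law of one depth.* Let $U_0=U$. For $1\le j\le m$, let
$$U_j=\mathcal K\Big\{\sum_{i=1}^j\mu_i\,\partial_yU_{j-i}+1(j=q)\frac\gamma6\,\partial_y^3U\Big\},\qquad H=\sum_{j=0}^mh^jU_j .$$
Suppress the argument $z$, and write $H^\pm$ for the versions on the two sides. By Lemma A.1, $H(s,0)=0$, and the derivatives of $H$ are $\lesssim1$ on the window. Extend $H$ to $y<0$ so that its first four $y$-derivatives remain $\lesssim1$.

If $\varrho>q$, take $\rho=\rho_+$ and $R=R_+$. If $\varrho\le q$, take $\rho=0$ and $R=0$; in that case $\varepsilon\lesssim h^\varrho$. Define
$$\Lambda(t,w)=H(s,\varepsilon(w+\rho))+\varepsilon\,\partial_yU(s,0)\,R(w).$$
We check that $\Lambda$ nearly solves the survival problem for $w+\xi$.

First let $w\le0$. If $\varrho>q$, then $R(w)=-(w+\rho)$ cancels the leading Taylor term of $H$, leaving $\tilde O(\varepsilon h(1+w^2))$. If $\varrho\le q$, then $\Lambda\lesssim\varepsilon|w|$. In both cases,
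$$|\Lambda(t,w)|\lesssim h^\varrho(1+w^2),\qquad w\le0. \tag{8}$$

Next let $w>0$. By Taylor's formula and Step 1, applying $\partial_t+\mathcal A_t$ to the first term of $\Lambda$ gives
$$\varepsilon^2\Big\{\partial_sH+\mu^n\partial_yH+\tfrac12\partial_y^2H+\tfrac{\varepsilon\kappa}{6}\partial_y^3H+\tilde O(h^\varrho)\Big\}.$$
By (4) and the definition of the $U_j$, all terms in braces of order $h^j$, $j\le m$, cancel. The second term of $\Lambda$ is controlled by (6) and by $\partial_t=\varepsilon^2\partial_s$. Hence
$$|(\partial_t+\mathcal A_t)\Lambda(t,w)|\lesssim h^\varrho(\varepsilon^2+e^{-cw}),\qquad w>0. \tag{9}$$

Fix $w>0$. Let $\bar\tau$ be the first time that $w+\xi\le0$, capped at $L/\varepsilon^2$. We claim that
$$\mathbb E\int_0^{\bar\tau}e^{-c(w+\xi(t))}\,dt\le C. \tag{10}$$
To see this, let $\psi(w)=\min\{e^{-cw},e^{cw_0}\}$ with $c$ small. If $\nu_t$ is the jump measure, then for $w>0$,
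$$e^{cw}\mathcal A_t\psi(w)\ge -c\varepsilon\mu^n+\int(e^{-cy}-1+cy)\,\nu_t(dy)-\int_{y<-w_0}e^{-cy}\,\nu_t(dy).$$
The first term is $o(1)$. The middle term is bounded away from zero, because the variance rate tends to one and the fourth moment is bounded. The last term is small for a large constant $w_0$. Since $\psi$ is bounded, Dynkin's formula gives (10).

Now apply Dynkin's formula to $\Lambda$ up to $\bar\tau$. By (9) and (10), the integral term is $\lesssim h^\varrho$.

On killed paths, the overshoot is at most the largest jump in the window, whose second moment is $\lesssim1$. By (8), these paths contribute $\tilde O(h^\varrho)$.

On surviving paths satisfying (7), Lemma A.1(a) shows that $\Lambda-1$ is negligible at the end of the window, because $z_+^2=O(L)$.

Therefore the survival probability is $\Lambda(0,w)+\tilde O(h^\varrho)$. Taking limits from the right in $w$, the functions $G_\pm(w)=\mathbb P[D_\pm\le w]$ satisfy
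$$|G_\pm(w)-H^\pm(0,\varepsilon(w+\rho_\pm))|\lesssim h^\varrho+\varepsilon e^{-cw},\qquad w\ge0. \tag{11}$$

*Step 4: combining the sides.* By independence, $\mathbb P[D_-\le D_+]=\int G_-\,dG_+$. From (11), $G_+(w)\lesssim\varepsilon(1+w)+h^\varrho$. Hence $\int e^{-cw}\,dG_+(w)\lesssim\varepsilon+h^\varrho$.

We may therefore replace $G_-$ by its approximation in (11), with error $\tilde O(h^\varrho+\varepsilon^2)$. Integrate by parts, and then use (11) for $G_+$. Since $\varepsilon^2\lesssim h^\varrho$, this gives
$$\mathbb P[D_-\le D_+]=1-\int_0^\infty H^+(0,y+\varepsilon\rho_+)\,\partial_yH^-(0,y+\varepsilon\rho_-)\,dy+\tilde O(h^\varrho).$$
Change variables, expand in $\varepsilon(\rho_--\rho_+)$, and integrate by parts again. Lemma A.2 yields
$$\mathbb P[D_-\le D_+]=\int_0^\infty H^-(0,y)\,\partial_yH^+(0,y)\,dy+1(m=q)\,\frac{\gamma h^q}{3}\langle\partial_yU,U\rangle(z)+\tilde O(h^\varrho). \tag{12}$$
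Expand the product and discard powers of $h$ above $m$. By the remarks after (2), the result has the form stated in Theorem 1. Denote this finite expansion by $\mathcal G(h,z)$.

*Step 5: fixed sample size.* Let $|z|\le\ell$. A Poisson variable with mean $n$ equals $n$ with probability at least $1/(e\sqrt n)$. So (7) also holds outside a negligible event when the sample size is $n$.

Up to a negligible error, (1) is thus an event determined by the observations in the two windows. These have total probability $p\lesssim h$. Let $\pi(j)$ be the probability of that event given $j$ observations in the windows, and apply Lemma A.3.

The function $\Psi(\eta)$ corresponds to the Poisson model with mean $n(1+\eta)$. The level is $a$ in Example 2, and $a/(1+\eta)$ in Example 1. For $|\eta|\le\varepsilon$, Steps 2–4 give $\Psi(\eta)=G(\eta)+\tilde O(h^\varrho)$, where
$$G(\eta)=\mathcal G\Big(h(1+\eta)^{-1/(2q+1)},\;(1+\eta)^{q/(2q+1)-\iota}\Big\{z-\frac{\iota\,\eta\,\theta_0(x)}{d\,h^q}\Big\}\Big).$$

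As functions of $\eta/\varepsilon\in[-1,1]$, both $\Psi$ and $G$ have derivatives of each fixed order that are $\lesssim1$. The Landau–Kolmogorov interpolation inequality, applied with a sufficiently high derivative, gives
$$\varepsilon^k|\Psi^{(k)}(0)-G^{(k)}(0)|\lesssim h^{\varrho-1/2}.$$
Moreover, $c_k\varepsilon^{-k}=O(h^{k/2})$, $c_1=0$, and the term $k=0$ needs no interpolation. Taking $k_0=2q+2$, we obtain
$$\mathbb P[T_n\le z]=\sum_{k\le k_0}c_kG^{(k)}(0)+\tilde O(h^\varrho).$$

In Example 2, the terms with $k\ge2$ are $\tilde O(1/n)$ and can be dropped.

In Example 1, they are finite sums of universal functions multiplied by factors $n^{-j}h^{-qi}h^{l}$, with $j\ge k/2$, $i\le k$ and $l\ge0$. Since $1/n$ is a multiple of $h^{2q+1}$, each factor is a multiple of a positive integer power of $h$. The power is one only for $k=i=2$, $j=1$ and $l=0$. That term equals
$$-\frac{\theta_0(x)^2}{2n\,d^2h^{2q}}F_q''(z)=-\frac{h\,\theta_0(x)}{2(q+1)^2}F_q''(z). \tag{13}$$
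Collecting powers of $h$ proves the theorem. ∎

### B.2 Proof of Theorem 2

Part (b) follows from (3), (5), (12) and (13).

Let $q=1$. Then $U(z,s,y)=u(s-z,y)$ for a function $u(r,y)$, and $\mathcal L=\partial_r+\frac12\partial_y^2+2r\partial_y$. Put $u_k=\partial_y^ku$, so that $\mathcal Lu_k=0$. The recursion $u_{k+2}=-2\partial_ru_k-4ru_{k+1}$ gives the following values at $y=0$:
$$u_1=g,\qquad u_2=-4rg,\qquad u_3=-2g'+16r^2g,$$
$$u_4=8g+16rg'-64r^3g,\qquad u_5=4g''-96rg-96r^2g'+256r^4g .$$

Define
$$P_0=\tfrac12\partial_ru,\qquad P_1=\tfrac13r\,\partial_ru+\tfrac16yu_1,$$
$$P_2=\tfrac1{96}\{u_4+8ru_3+8(r^2-y)u_2-(8+32r^3)u_1\},$$
$$S=\tfrac1{48}\{u_4+8ru_3+16(r^2-y)u_2-8u_1\}.$$
Using $\mathcal L(Au_k)=(\mathcal LA)u_k+(\partial_yA)u_{k+1}$, one checks that $\mathcal LP_j=-r^ju_1$ and $\mathcal LS=-u_3/6$. The boundary values above show that all four functions vanish at $y=0$. They belong to $\mathcal S$, so Lemma A.1(a) gives $P_j=\mathcal K(r^ju_1)$ and $S=\mathcal K(u_3/6)$.

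Their $y$-derivatives at $y=0$ are
$$\partial_yP_0=\frac{g'}2,\qquad \partial_yP_1=\frac{rg'}3+\frac g6,\qquad \partial_yP_2=\frac{g''}{24}+\frac{rg}3+\frac{r^2g'}6,\qquad \partial_yS=\frac{g''}{12}+\frac{4rg}3 .$$

For a function $V(r,y)$, let $I_V(z)=\int_0^\infty V(z,y)\,u_1(-z,y)\,dy$. Differentiate, integrate by parts, and use $u_2(-z,0)=4zg(-z)$. This gives
$$I_V'(z)=\tfrac12\,g(-z)\,\partial_yV(z,0)+I_{\mathcal LV}(z). \tag{14}$$
With $V=u$, this recovers $F_1'=f$. With $V=u_1$, it gives $I_{u_1}'=-4zf$, so $\langle\partial_yU,U\rangle=I_{u_1}=4J$. Here and below, integration constants are fixed by decay at infinity (Lemma A.1).

*Drift.* A term $r^j$ in the right drift corresponds to $(-1)^{j+1}r^j$ in the left drift. Its contribution to (12) is
$$\Delta_j(z)=(-1)^{j+1}I_{P_j}(z)-I_{P_j}(-z).$$
When we differentiate using (14), the two terms involving $\mathcal LP_j$ cancel. What remains is
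$$\Delta_j'(z)=\tfrac12\{(-1)^{j+1}g(-z)\,\partial_yP_j(z,0)+g(z)\,\partial_yP_j(-z,0)\}.$$
Note that $K'(z)=g''(z)g(-z)-g(z)g''(-z)$. Integration then gives
$$\Delta_0=-\frac f2,\qquad \Delta_1=\frac{zf}3,\qquad \Delta_2=\frac J3-\frac K{48}-\frac{z^2f}6 .$$
By (5) with $s=r+z$,
$$\mu_1=2\alpha r^2+(4\alpha-2\beta)zr+2(\alpha-\beta)z^2 .$$
The drift therefore contributes $2\alpha(J/3-K/48)+\beta z^2f/3$ to $E_1$.

*Skewness.* The source $\gamma u_3/6$ has opposite signs on the two sides, so it contributes $-\gamma\{I_S(z)+I_S(-z)\}$. By (14),
$$\frac{d}{dz}\{I_S(z)+I_S(-z)\}=\frac{K'(z)}{24}+\frac83zf(z)-\frac16\{I_{u_3}(z)-I_{u_3}(-z)\}.$$
The last difference is the integral of a $y$-derivative:
$$I_{u_3}(z)-I_{u_3}(-z)=\big[u_2(z,y)u_1(-z,y)-u_2(-z,y)u_1(z,y)\big]_{y=0}^{\infty}=16zf(z).$$
So the contribution is $-\gamma K/24$.

Finally, the overshoot term in (12) contributes $4\gamma J/3$. Adding (13) proves (a). ∎

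### B.3 Proof of Theorem 3

(a) The estimated parameters are consistent. So, with probability tending to one, $\hat q=q$, $\hat\delta$ is bounded below, and the bootstrap model satisfies Assumption A with a fixed larger constant $M$. Condition (A3) holds because its errors follow a normal mixture whose scale is Lipschitz in the regressor.

Apply Theorem 1 to both models and compare the expansions at a common $t$. The two scales $dh^q$ have ratio $1+O_{\mathbb P}(\delta_n^{\mathfrak s-q})$. Since $zF_q'(z)$ and $zE_j'(z)$ are bounded, this changes the expansion by $O_{\mathbb P}(\delta_n^{\mathfrak s-q})$.

The difference in the coefficients of the $j$th term contributes $O_{\mathbb P}(h^j\delta_n^{\mathfrak s-q-j})$. This is of smaller order, because $h/\delta_n\to0$.

The remainders are $\tilde O(h^\varrho)=o(\delta_n^{\mathfrak s-q})$. If $\varrho=\mathfrak s-q$, this holds because $h/\delta_n$ is polynomially small. If $\varrho=q+1$, it holds because $\tilde O(h^{q+1})=o(n^{-1/2})$.

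(b) Take $X$ uniform on $[x-1/2,x+1/2]$ and independent standard normal errors. Let $\chi$ be smooth, supported in $[-1,1]$, and equal to $v^q$ on $[-1/2,1/2]$. For a small constant $\eta>0$, consider
$$\theta^{(0)}(x+v)=v^q,\qquad \theta^{(1)}(x+v)=v^q+\eta\,\delta_n^{\mathfrak s}\chi(v/\delta_n).$$
Since $|\chi'(v)|\le C|v|^{q-1}$, both functions are non-decreasing for large $n$.

Both models belong to $\mathcal P$ for large $M$. They have all $b_{ij}=0$ and $\kappa=0$, with $d=1$ and $d=1+\eta\delta_n^{\mathfrak s-q}$ respectively. By the construction in Section B.1, all $E_j$ vanish. The two sampling distribution functions are therefore $F_q(t/(dh^q))+o(\delta_n^{\mathfrak s-q})$.

Now $dh^q$ is proportional to $d^{1/(2q+1)}$, and $zF_q'(z)$ is not identically zero. So these distribution functions are at least $c\eta\delta_n^{\mathfrak s-q}$ apart in supremum norm.

The Kullback–Leibler divergence between the two samples is at most $C\eta^2n\delta_n^{2\mathfrak s+1}=C\eta^2$. For small $\eta$, their total variation distance is at most $1/2$. Le Cam's two-point argument completes the proof. ∎

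### B.4 Proof of Theorem 4

The scale $h$ does not depend on $b$. Theorem 1 applies with $\mathfrak s=q+2$, and here $\alpha=b$ and $\beta=\gamma=0$. By (3), (5) and (12),
$$\mathbb P[\hat\theta_n(x)\le\theta_0(x)]=\tfrac12+h(q+1)bA_{q+1}(0)+o(h),\qquad A_{q+1}(0)<0. \tag{15}$$
Let $\varpi=n^{-1/(2q+3)}/\log n$. We show that the bootstrap counterpart of (15) depends, up to $o_{\mathbb P}(h)$, only on the observations within distance $\varpi$ of $x$.

Define
$$\Xi(u)=N^*(u)+n\mathcal D(u-x)^{q+1},\qquad N^*(u)=\sum_i(W_i-1)(Y_i-\hat\theta_n(x))\,1(X_i\le u).$$
Let $u_*$ be the last point of the diagram that does not exceed $x$. By the switch relation, $\tilde\theta_n^*(x)\le\hat\theta_n(x)$ exactly when the minimum of $\Xi$ over diagram points $u\ge u_*$ is at most its minimum over diagram points $u\le u_*$.

Exchangeability and $\sum_iW_i=n$ imply that, for every index set $A$ and all real $\lambda_i$,
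$$\mathbb E^*\Big\{\sum_{i\in A}(W_i-1)\lambda_i\Big\}^2\le C\sum_{i\in A}\lambda_i^2 .$$
By the Rademacher–Menshov inequality (Móricz, 1976), the same bound holds for the maximal partial sum, with an additional factor $(\log n)^2$.

Apply this with $\lambda_i=Y_i-\hat\theta_n(x)$ on dyadic neighborhoods of $x$, and sum the Chebyshev bounds. The bootstrap probability that
$$\sup_{|u-x|\le2^{k+1}\varpi}|N^*(u)-N^*(x)|>\tfrac14n\mathcal D(2^k\varpi)^{q+1}\quad\text{for some }k\ge0$$
is then $O_{\mathbb P}((\log n)^2/(n\varpi^{2q+1}))$. This is $o_{\mathbb P}(h)$, because $2/(2q+3)>1/(2q+1)$.

With $\lambda_i=1$, Chebyshev's inequality shows that $u_*\ge x-\varpi/2$ except with bootstrap probability $O_{\mathbb P}(1/(n\varpi))=o_{\mathbb P}(h)$.

Outside these two events, $\Xi(u)>\Xi(u_*)$ whenever $|u-x|\ge\varpi$. Hence
$$\mathbb P^*[\tilde\theta_n^*(x)\le\hat\theta_n(x)]=\Pi_n+o_{\mathbb P}(h),$$
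where $\Pi_n$ is the bootstrap probability of the same comparison restricted to $|u-x|<\varpi$. By exchangeability, $\Pi_n$ is a function of $\hat\theta_n(x)$ and of the observations in that interval.

Since $hL=o(\varpi)$, (7) at $z=\pm\ell$ and the switch relation show that, with probability tending to one, $\hat\theta_n(x)$ equals the isotonic fit computed from those observations. We may thus take $\Pi_n$ to be a function of those observations alone, and the same function for every $b$.

For any two values of $b$, the laws of those observations have Kullback–Leibler divergence $O(n\varpi^{2q+3})=o(1)$. So $(\Pi_n-\frac12)/h$ cannot converge in probability to different constants under the two laws. By (15), an error of $o_{\mathbb P}(h)$ requires convergence to $(q+1)bA_{q+1}(0)$. This can hold for at most one $b$. ∎
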